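# The non-relativistic limit of scattering states for the Vlasov–Maxwell system with large data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the large time behavior of the three-dimensional relativistic Vlasov–Maxwell system, uniformly in the speed of light $c$, for smooth localized data of arbitrary size. No symmetry or decay of the solution is assumed. We construct modified wave operators and show that the resulting scattering state carries exactly the absolutely continuous part of the asymptotic velocity distribution. Our main result is that the scattering states converge in $L^1_{\rm loc}$ to that of the Vlasov–Poisson system as $c\to\infty$. In fact, the profiles of the solutions converge uniformly for all times.

## 1. Introduction

For $1\le c<\infty$, we consider the relativistic Vlasov–Maxwell system
$$
\left.\begin{aligned}
&\partial_tf_c+v_c(p)\cdot\nabla_xf_c+\big(E_c+c^{-1}v_c(p)\times B_c\big)\cdot\nabla_pf_c=0,\\
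&\partial_tE_c=c\nabla\times B_c-j_c,\qquad \nabla\cdot E_c=\rho_c,\\
&\partial_tB_c=-c\nabla\times E_c,\qquad\quad\ \ \nabla\cdot B_c=0,
\end{aligned}\right\}\tag{1.1}
$$
where $x,p\in\mathbb R^3$ and
$$
\gamma_c(p)=\sqrt{1+\frac{|p|^2}{c^2}},\qquad v_c(p)=\frac p{\gamma_c(p)},\qquad \rho_c=\int f_c\,dp,\qquad j_c=\int v_cf_c\,dp .
$$
The value $c=\infty$ stands for the repulsive Vlasov–Poisson system, in which $v_\infty(p)=p$, $B_\infty=0$ and $E_\infty=\nabla\Delta^{-1}\rho_\infty$. We write $\mathbf F_c=(E_c,B_c)$ and $\mathbb A_c=\nabla v_c$.

Fix $0\le f^0\in C_c^\infty(\mathbb R^6)$, with mass $M$ and spatial density $\rho^0$, and divergence-free fields $\tilde E,\tilde B\in C_c^\infty(\mathbb R^3)$. We choose the origin of time so that the data are given at a time $t_0\ge1$ for which the spatial supports of $f^0,\tilde E,\tilde B$ lie in $\{|x|<t_0/2\}$. We impose $f_c(t_0)=f^0$ and, when $c<\infty$,
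$$
E_c(t_0)=\nabla\Delta^{-1}\rho^0+\tilde E,\qquad B_c(t_0)=\tilde B .\tag{1.2}
$$

These problems have unique global smooth solutions. For $c=\infty$ this is due to [21, 27]. For $c<\infty$ it is the theorem of the recent preprint [23], which covers smooth data that satisfy the constraints, with compactly supported particle density and finite-energy fields having bounded derivatives of all orders. We use no estimate from [23]: our proofs apply to any family of global smooth solutions with the data above.

For $z\in\mathbb R^6$, let $\Phi_c(t)z=(X_c(t),P_c(t))$ be the characteristic
$$
\dot X_c=v_c(P_c),\qquad \dot P_c=E_c(t,X_c)+c^{-1}v_c(P_c)\times B_c(t,X_c),\qquad \Phi_c(t_0)z=z .
$$
The map $\Phi_c(t)$ preserves Lebesgue measure, and $f_c(t)\circ\Phi_c(t)=f^0$. We set
$$
V_c(t)=v_c(P_c(t)),\qquad Z_c(t)=X_c(t)-tV_c(t),
$$
and we often drop the subscript $c$ in proofs. The constant implicit in $\lesssim$ may depend on the data and on the auxiliary parameters $Q,\Lambda$ introduced below. It never depends on $c$ or on time.

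The limit $c\to\infty$ on bounded time intervals goes back to Asano and Ukai [1], Degond [10] and Schaeffer [28]. Near homogeneous equilibria, long time estimates appear in [16], and a limit uniform in time was recently obtained for a linearized problem [29]. Small solutions near vacuum [2, 15] exhibit modified scattering, both for Vlasov–Poisson [8, 20] and for Vlasov–Maxwell [3, 7, 22, 26]. For large Vlasov–Poisson solutions, modified scattering is known in and near spherical symmetry [4, 24], or under an assumed decay rate of the field [25].

Hong and Pankavich [17] proved that scattering states converge as $c\to\infty$ for small data and an instantaneous short-range interaction. In [17, Remark 1.5] they raise the corresponding question for small solutions of the Vlasov–Maxwell system. Here we prove convergence for that system without any restriction on the size of the data.

### 1.1. Outline of results

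We first show that velocities settle down at a rate independent of $c$.

**Theorem 1.1** (Asymptotic velocities). *For every $1\le c\le\infty$ there is $V_c^+\in L^2(f^0dz)$, with $|V_c^+|<c$ almost everywhere, such that*
$$
\|V_c(t)-V_c^+\|_{L^2(f^0dz)}+\|t^{-1}X_c(t)-V_c^+\|_{L^2(f^0dz)}\lesssim t^{-1/2}.\tag{1.3}
$$

Let $\mu_c$ be the image of $f^0dz$ under $V_c^+$. Let $\mu_c^{\rm ac}$ be its absolutely continuous part, and let $m_c$ be the mass of its singular part. For $|y|,|w|<c$, put
$$
\mathcal E_c(y,w)=\frac{(1-|w|^2/c^2)(y-w)}{4\pi\big(|y-w|^2-c^{-2}|w\times(y-w)|^2\big)^{3/2}} .
$$
This is the electric field at time $1$ of a unit charge moving on the line $x=tw$. The asymptotic Lorentz force and acceleration are
$$
K_c^+(y)=\int\Big[\mathcal E_c(y,w)+\frac yc\times\Big(\frac wc\times\mathcal E_c(y,w)\Big)\Big]d\mu_c(w),\qquad a_c(p)=\mathbb A_c(p)K_c^+(v_c(p)).\tag{1.4}
$$
The integral converges absolutely for almost every $|y|<c$, and we set $K_c^+=0$ at the other points. The profile of the solution is
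$$
g_c(t,x,p)=f_c\big(t,\,x+tv_c(p)-a_c(p)\log t,\,p\big).
$$

We say that $z\in\mathbb R^6$ *scatters* if there are $X^+,P^+,a^+\in\mathbb R^3$ such that
$$
P_c(t)\to P^+,\qquad Z_c(t)+a^+\log t\to X^+\qquad\text{as }t\to\infty .
$$
Let $\mathcal S_c$ be the set of such $z$, and define $\mathcal W_c^+(z)=(X^+,P^+)$ on $\mathcal S_c$.

**Theorem 1.2** (Scattering). *Let $1\le c\le\infty$.*

1. *We have $a^+=a_c(P^+)$ almost everywhere on $\mathcal S_c$. The map $\mathcal W_c^+$ carries Lebesgue measure on $\mathcal S_c$ to Lebesgue measure on $\mathbb R^6$.*
2. *Let $f_c^+\,dx\,dp$ be the image of $\mathbf 1_{\mathcal S_c}f^0dz$ under $\mathcal W_c^+$. Then $g_c(t)\rightharpoonup f_c^+$ weakly in $L^2(\mathbb R^6)$ as $t\to\infty$, uniformly in $c$. For $c=\infty$ the convergence is strong in $L^1_{\rm loc}$.*
3. *The image of $f_c^+\,dx\,dp$ under $(x,p)\mapsto v_c(p)$ is $\mu_c^{\rm ac}$. In particular, $\|f_c^+\|_{L^1}=M-m_c$.*

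Our main result is the following. We use the conventions $g_c(\infty)=f_c^+$ and $V_c(\infty)=V_c^+$.

**Theorem 1.3** (Non-relativistic limit). *For every compact $\Omega\subset\mathbb R^6$,*
$$
\lim_{c\to\infty}\ \sup_{t_0\le t\le\infty}\Big\{\|g_c(t)-g_\infty(t)\|_{L^1(\Omega)}+\|V_c(t)-V_\infty(t)\|_{L^1(f^0dz)}\Big\}=0.\tag{1.5}
$$
*In particular, $f_c^+\to f_\infty^+$ in $L^1_{\rm loc}(\mathbb R^6)$. Moreover, $K_c^+\to K_\infty^+$ in $L^1_{\rm loc}(\mathbb R^3)$, and*
$$
\limsup_{c\to\infty}\|f_c^+-f_\infty^+\|_{L^1(\mathbb R^6)}\le m_\infty,\qquad \limsup_{c\to\infty}m_c\le m_\infty .\tag{1.6}
$$
*If $m_\infty=0$, then (1.5) holds with $\Omega=\mathbb R^6$.*

**Remark 1.4.** The condition $m_\infty=0$ concerns the Vlasov–Poisson solution alone. By Proposition 4.2, it holds whenever $\|E_\infty(t)\|_{L^\infty}\lesssim t^{-2}$, as for the small solutions of [2] and the spherically symmetric solutions of [24]. We do not know whether $m_c=0$ for all data. The convergence of velocities in (1.5) concerns the whole mass, including any part that does not scatter.

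**Remark 1.5.** For their small solutions, Hong and Pankavich obtain the rate $O(c^{-2})$, and they suggest the same order for Vlasov–Maxwell. We prove no rate for general data. Also, for fixed finite $c$, we prove only weak convergence of the profile as $t\to\infty$. The joint limit $(t,c)\to(\infty,\infty)$ is strong in $L^1_{\rm loc}$.

### 1.2. Quantum mechanical analogy

The logarithmic correction is the classical form of Dollard's modification for Coulomb scattering [11, 12]. Composition with $\mathcal W_c^+$ is an isometry of $L^2(\mathbb R^6)$, just as a Møller operator is an isometry of the state space. Part 3 of Theorem 1.2 is the analogue of completeness on the absolutely continuous subspace. The further assertion $m_c=0$ would correspond to the absence of singular spectrum.

### 1.3. Outline of the proofs

From [17] we take the idea of comparing scattering states through classical wave operators. In that paper, pointwise decay of the field makes the wave operators close to the identity in $C^1$. We have no such decay, so we estimate the flow in measure.

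Our only source of decay is a dilation identity. Such identities are classical for Vlasov–Maxwell [13], and the non-relativistic version is due to Illner and Rein [18] and Perthame [19]. Subtracting a proper time term gives a functional that is bounded uniformly in $c$. It controls the rescaled field $t^2\mathbf F_c(t,ty)$ locally in $L^2$ and makes it converge in $H^{-3}$.

This weak convergence handles the low frequencies of the force. At high frequencies, we write the force as a Coulomb-type term plus a derivative along the motion of the particle. This is a form of the mechanism of Glassey and Strauss [14] and of Bouchut, Golse and Pallard [5]. Liouville's theorem then controls the errors for characteristics on which $|Z_c|$ grows slowly, and the wave operators converge uniformly in $c$.

The dilation identity itself only gives $|Z_c|\lesssim t^{1/2}$ in the mean. At that size the Coulomb-type term is critical. We gain a power by bounding the time that two characteristics spend close together, in the spirit of Pfaffelmoser [27], and this yields part 3 of Theorem 1.2. Finally, the uniformity in $c$ and the injectivity of $\mathcal W_\infty^+$ reduce Theorem 1.3 to bounded time intervals.

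### 1.4. Organization of the paper

Section 2 contains the dilation identity, the proof of Theorem 1.1 and the analysis of the fields. Section 3 treats the characteristics on one dyadic time interval. Theorem 1.2 is proved in Section 4, and Theorem 1.3 in Section 5.

## 2. Preliminaries

### 2.1. Properties of the relativistic velocity

The matrix $\mathbb A_c$ has eigenvalues $\gamma_c^{-1},\gamma_c^{-1},\gamma_c^{-3}$, and $|\nabla\mathbb A_c|\lesssim1$. For $Q\ge1$, let $U_Q$ be the ball $v_c(\{|p|\le Q\})$. The following facts hold uniformly in $c$:

- on $U_Q$ we have $|y|\le Q$ and $|y|/c\le Q/\sqrt{1+Q^2}<1$;
- $v_c$ is $1$-Lipschitz, and $v_c^{-1}$ is Lipschitz on $U_Q$;
- $\operatorname{dist}(U_Q,\mathbb R^3\setminus U_{Q+1})\gtrsim1$.

### 2.2. Basic inequalities

Let $c<\infty$. By finite speed of propagation, $f_c=0$ and $\mathbf F_c=(\nabla\Delta^{-1}\rho^0,0)$ in the region $|x|\ge t_0/2+c(t-t_0)$, which contains a neighborhood of $\{|x|\ge ct\}$. Conservation of energy gives
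$$
\iint c^2(\gamma_c-1)f_c\,dx\,dp+\|\mathbf F_c(t)\|_{L^2}^2\lesssim1.\tag{2.1}
$$

**Lemma 2.1** (Dilation estimate). *For $1\le c\le\infty$ and $t\ge t_0$,*
$$
\iint\Big|v_c(p)-\frac xt\Big|^2f_c\,dx\,dp+\|\mathbf F_c(t)\|_{L^2(tU_Q)}^2\lesssim\frac1t.\tag{2.2}
$$

*Proof.* Let $c<\infty$. For $|x|<ct$, set $\lambda=\sqrt{1-|x|^2/(ct)^2}$ and
$$
d=c^2t\gamma-x\cdot p-c^2t\lambda=\frac{t\gamma}2\Big(\Big|v-\frac xt\Big|^2+c^2(\gamma^{-1}-\lambda)^2\Big).
$$
Direct differentiation gives
$$
(\partial_t+v\cdot\nabla_x)d=-\frac d{t\lambda\gamma}\le0,\qquad\nabla_pd=tv-x.
$$
Therefore
$$
\frac d{dt}\iint d\,f\le t\int j\cdot E-\int x\cdot(\rho E+c^{-1}j\times B).
$$
The energy and momentum of the field satisfy
$$
\begin{aligned}
\partial_t\tfrac12|\mathbf F|^2+c\nabla\cdot(E\times B)&=-j\cdot E,\\
c^{-1}\partial_t(E\times B)&=\nabla\cdot\big(E\otimes E+B\otimes B-\tfrac12|\mathbf F|^2\mathbb I_3\big)-\rho E-c^{-1}j\times B .
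\end{aligned}
$$
Multiply these by $t$ and $-x$, respectively, and integrate. The boundary terms vanish because $|\mathbf F|=O(|x|^{-2})$. Adding the three relations shows that
$$
\mathcal D(t)=\iint d\,f\,dx\,dp+\int\Big(\frac t2|\mathbf F|^2-\frac xc\cdot(E\times B)\Big)dx
$$
is nonincreasing.

Since $c|\gamma^{-1}-\lambda|\le|v|^2+|x/t|^2$, we have $\mathcal D(t_0)\lesssim1$. The field integrand is nonnegative for $|x|\ge ct$, where $B=0$. For $|x|<ct$ it is at least $\frac12(t-|x|/c)|\mathbf F|^2$. This proves (2.2).

For $c=\infty$, take $d=\frac t2|p-x/t|^2$ and use the identities $\frac d{dt}\frac12\int|E|^2=-\int j\cdot E$ and $\int\rho\,x\cdot E=\frac12\int|E|^2$. ∎

Split $\rho_c=\rho'+\rho''$, where $\rho'=\int_{|p|\le Q+1}f_c\,dp$. For every $\eta>0$ we have $\rho'\lesssim\eta^3+\eta^{-2}\int|v_c-x/t|^2f_c\,dp$. Also, $|v_c(p)-x/t|\gtrsim1$ when $x\in tU_Q$ and $|p|>Q+1$. Optimizing in $\eta$ and using (2.2), we get
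$$
\|\rho'(t)\|_{L^{5/3}}\lesssim t^{-3/5},\qquad\|\rho''(t)\|_{L^1(tU_Q)}\lesssim t^{-1}.\tag{2.3}
$$
When $c=\infty$, the first bound holds for the whole density.

### 2.3. Asymptotic velocities and fields

*Proof of Theorem 1.1.* Let $Y=X/t$. Then $\dot Y=(V-Y)/t$, and $\|V-Y\|_{L^2(f^0dz)}\lesssim t^{-1/2}$ by (2.2). Integration in time gives (1.3), together with $\|V_c^+\|_{L^2(f^0dz)}\lesssim1$. In particular, $V(2^n)\to V^+$ almost everywhere with respect to $f^0dz$. For $c<\infty$, Fatou's lemma and (2.1) show that $(1-|V^+|^2/c^2)^{-1/2}$ is integrable, so $|V^+|<c$ almost everywhere. ∎

**Lemma 2.2** (Limit of the rescaled field). *There is $\mathbf F_c^+\in H^{-3}(\mathbb R^3)$ such that*
$$
\|t^2\mathbf F_c(t,t\,\cdot)-\mathbf F_c^+\|_{H^{-3}}\lesssim t^{-1/2}.\tag{2.4}
$$
*In $\{|y|<c\}$ it is the function*
$$
\mathbf F_c^+(y)=\int\Big(\mathcal E_c(y,w),\ \frac wc\times\mathcal E_c(y,w)\Big)d\mu_c(w).
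$$

*Proof.* Let $c<\infty$, and let $S(\theta)$ be the group generated by $(E,B)\mapsto(c\nabla\times B,-c\nabla\times E)$. It is unitary on $H^{-3}$ and fixes fields of the form $(\nabla\phi,0)$. The field $t^2\mathbf F(t\theta,ty)$ solves Maxwell's equations in the variables $(\theta,y)$, with current
$$
j^{(t)}(\theta)=\int V(t\theta)\,\delta_{\theta Y(t\theta)}\,f^0dz .
$$
The map $a\mapsto\delta_a\in H^{-3}$ is bounded and Lipschitz. Hence (1.3) gives
$$
\Big\|j^{(t)}(\theta)-\int w\,\delta_{\theta w}\,d\mu_c(w)\Big\|_{H^{-3}}\lesssim(t\theta)^{-1/2},\qquad \frac{t_0}t\le\theta\le1 .
$$
At $\theta=t_0/t$, the rescaled field differs from $(M\nabla\Delta^{-1}\delta_0,0)$ by a field whose Fourier transform is $O(1/t)$ in $L^\infty$. Duhamel's formula now gives (2.4), with
$$
\mathbf F_c^+=\int\Big[(\nabla\Delta^{-1}\delta_0,0)-\int_0^1S(1-\theta)(w\delta_{\theta w},0)\,d\theta\Big]d\mu_c(w).
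$$
The bracket is the retarded field, at time $1$, of a unit charge that rests at the origin until time $0$ and then moves with velocity $w$. Inside the light cone of the origin, the retarded potentials involve only the moving part of this world line. There the field is $(\mathcal E_c,c^{-1}w\times\mathcal E_c)$.

For $c=\infty$, the claim follows directly from (1.3) and $\|\nabla\Delta^{-1}(\delta_a-\delta_b)\|_{H^{-3}}\lesssim|a-b|$. ∎

Since $w\times(y-w)=y\times(y-w)$, the kernel $\mathcal E_c$ is the product of $1-|w|^2/c^2$ and a function of $(y/c,y-w)$. That function is smooth for $|y/c|<1$ and $y\ne w$, and it is homogeneous of degree $-2$ in its second argument. Define
$$
H_c(y)=1+\int|y-w|^{-5/2}d\mu_c(w),\qquad\text{so that}\qquad\|H_c\|_{L^1(U_Q)}\lesssim1 .
$$
Interpolating between the bounds for the kernel and for its gradient, we obtain, for $y,y'\in U_Q$,
$$
|\mathbf F_c^+(y)|\lesssim H_c(y),\qquad|\mathbf F_c^+(y)-\mathbf F_c^+(y')|\lesssim|y-y'|^{1/2}\big(H_c(y)+H_c(y')\big).\tag{2.5}
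$$
The same bounds hold for $K_c^+$ and for $a_c\circ v_c^{-1}$.

### 2.4. A decomposition of the Lorentz force

For a fixed vector $v\in U_Q$ and a length $\ell>0$, write
$$
\beta=\frac vc,\qquad K^v=E_c+\beta\times B_c,\qquad D_v=\partial_t+v\cdot\nabla,\qquad k_\ell(x)=|x|^{-2}\mathbf 1_{|x|\le\ell}.
$$

**Lemma 2.3.** *There are functions $\psi_\beta$, supported in the unit ball, with integral one and uniformly bounded in every $C^k$, such that $\psi_{\beta,\ell}=\ell^{-3}\psi_\beta(\cdot/\ell)$ satisfies*
$$
K^v=\psi_{\beta,\ell}*K^v+R^v+D_vG^v .
$$
*Here $|R^v|\lesssim k_\ell*\rho_c$ and $|G^v|\lesssim k_\ell*|\mathbf F_c|$. Moreover, for every ball $O$, with $\ell$-neighborhood $O_\ell$,*
$$
\Big\|\sup_{v\in U_Q}|\nabla G^v|\Big\|_{L^2(O)}\lesssim\|\mathbf F_c\|_{L^2(O_\ell)}.
$$

*Proof.* The elliptic operator $\mathcal L=(\beta\cdot\nabla)^2-\Delta$ satisfies
$$
c^{-2}\partial_t^2-\Delta=c^{-2}D_v(\partial_t-v\cdot\nabla)+\mathcal L.
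$$
Combining this with the wave equations for $E$ and $B$, and using (1.1), we find
$$
\begin{aligned}
\mathcal LE&=-\nabla\rho+c^{-1}(\beta\cdot\nabla)j-c^{-1}D_v\big(\nabla\times B-(\beta\cdot\nabla)E\big),\\
\mathcal LB&=c^{-1}\nabla\times j+c^{-1}D_v\big(\nabla\times E+(\beta\cdot\nabla)B\big).
\end{aligned}\tag{2.6}
$$
These identities also hold for $c=\infty$.

A fundamental solution of $\mathcal L$ is $\Gamma_\beta=(4\pi)^{-1}(|x|^2-|\beta\times x|^2)^{-1/2}$. Choose a smooth cutoff $\chi$, supported in the unit ball and equal to one near zero, and put $\psi_\beta=\delta_0-\mathcal L(\chi\Gamma_\beta)$. Then
$$
K^v=\psi_{\beta,\ell}*K^v+\big(\chi(\cdot/\ell)\Gamma_\beta\big)*\mathcal LK^v .
$$
Insert (2.6) and move one spatial derivative onto the kernel, whose gradient is $O(k_\ell)$. The terms containing $\rho$ and $j$ define $R^v$, and the others define $D_vG^v$. The pointwise bounds follow because $|j|\le c\rho$ and $c\ge1$.

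Finally, $\nabla G^v$ is $c^{-1}$ times a Fourier multiplier applied to $\mathbf F$. Its symbol is a combination of the functions $\xi_i\xi_j\widehat{\chi\Gamma_\beta}(\xi)$, rescaled by $\ell$, with coefficients polynomial in $\beta$. Each $\beta$-derivative of $\Gamma_\beta$ is smooth away from zero and homogeneous of degree $-1$. So the symbol and its $\beta$-derivatives are bounded for $|\beta|\le Q/\sqrt{1+Q^2}$. Sobolev's inequality in $\beta$ and Plancherel's theorem give the last estimate. It localizes because the kernel is supported in $|x|\le\ell$. ∎

## 3. Analysis of the characteristic flow

### 3.1. One dyadic time interval

Throughout this section $T$ is large, depending only on $Q$ and the data, and
$$
1\le L\le T^{0.51},\qquad u=L/T,\qquad\mathcal A\subset\{z:\ |P(T)|\le Q,\ |Z(T)|\le L\},
$$
with $\mathcal A$ measurable. For $z\in\mathcal A$, put
$$
v=V(T),\qquad \Pi(t)=T\big(P(t)-P(T)\big).
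$$
Let $t^*=t^*(z)$ be the first time in $[T,2T]$ at which $|\Pi|=L$, and let $t^*=2T$ if there is no such time. For $T\le t\le t^*$ we have
$$
|P(t)|\le Q+1,\qquad|V(t)-v|\le u,\qquad|X(t)-tv|\le2L.\tag{3.1}
$$
We also record the identity
$$
Z(t)-Z(T)=\int_T^t(V(s)-v)\,ds-t\,(V(t)-v).\tag{3.2}
$$

Let $n(t,x)\,dx$ be the image under $X(t)$ of Lebesgue measure on $\{z\in\mathcal A:t\le t^*\}$. These characteristics satisfy $|V-X/t|\le3u$, so Liouville's theorem gives
$$
\|n(t)\|_{L^\infty}\lesssim u^3,\qquad\|n(t)\|_{L^2}\lesssim|\mathcal A|^{1/2}u^{3/2}.\tag{3.3}
$$
If $\ell\le T^{9/10}$, the $\ell$-neighborhood of the support of $n(t)$ lies in $tU_{Q+2}$. On that set the $L^2$ norm of $\mathbf F(t)$ is $O(T^{-1/2})$ by (2.2). Define
$$
\bar\Pi(t)=T\int_T^t(\psi_{\beta,\ell}*K^v)(s,X(s))\,ds,\qquad I=k_\ell*n .
$$

**Lemma 3.1.** *For $0<\ell\le T^{9/10}$ and every integer $N\ge1$,*
$$
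\int_{\mathcal A}\sup_{[T,t^*]}|\Pi-\bar\Pi|\,dz\lesssim T\int_T^{2T}\!\!\int I\rho_c\,dx\,dt+NT^{1/2}\sup_t\|I(t)\|_{L^2}+|\mathcal A|^{1/2}L^{3/2}\big(u+N^{-1/2}\big).\tag{3.4}
$$

*Proof.* By Lemma 2.3, along the characteristic,
$$
\frac1T\frac d{dt}(\Pi-\bar\Pi)=R^v+\frac d{dt}\big[G^v(t,X(t))\big]+c^{-1}(V-v)\times B-\big((V-v)\cdot\nabla\big)G^v .
$$
Let $s_i=T+iT/N$ for $0\le i\le N$. At every grid time $s_i\le t^*$, the quantity $|\Pi-\bar\Pi|$ is at most
$$
T\int_T^{t^*}|R^v|\,dt+T\sum_{s_k\le t^*}|G^v(s_k,X(s_k))|+L\int_T^{t^*}\big(|B|+|\nabla G^v|\big)dt .
$$
Integrate over $\mathcal A$. The first two terms give the first two terms of (3.4), since
$$
\int n\,(k_\ell*\rho)=\int I\rho,\qquad\int n\,(k_\ell*|\mathbf F|)\lesssim T^{-1/2}\|I\|_{L^2}.
$$
By (3.3) and Lemma 2.3, the third contributes at most a constant times $LT^{1/2}|\mathcal A|^{1/2}u^{3/2}=u|\mathcal A|^{1/2}L^{3/2}$.

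Between grid times we use the cruder bound
$$
\Big|\frac d{dt}(\Pi-\bar\Pi)\Big|\lesssim T\,\Theta(t,X(t)),\qquad \Theta=|\mathbf F|+\ell^{-3}\mathbf 1_{|x|\le\ell}*|\mathbf F|.
$$
The increment since the preceding grid time is then $\lesssim T^{3/2}N^{-1/2}\big(\int_T^{t^*}\Theta^2dt\big)^{1/2}$. By (2.2) and (3.3), $\int_{\mathcal A}\int_T^{t^*}\Theta^2\,dt\,dz\lesssim u^3$. The Cauchy–Schwarz inequality gives the remaining term of (3.4). ∎

### 3.2. Characteristics close to the free flow

From now on, $\delta=1/200$.

**Proposition 3.2.** *If $L=T^\delta$, then*
$$
\int_{\mathcal A}\sup_{T\le t\le t^*}\Big|\Pi(t)-\Big(1-\frac Tt\Big)K_c^+(v)\Big|\,dz\lesssim T^{-1/60}.
$$

*Proof.* By Liouville's theorem, the distribution of $v$ on $\mathcal A$ has density $\lesssim L^3$. In particular, $|\mathcal A|\lesssim L^3$. Take $r=T^{-1/10}$, $\ell=rT$ and $N=\lceil r^{-2/3}\rceil$. Young's inequality gives
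$$
\|I\|_{L^\infty}\lesssim\ell u^3,\qquad \|I\|_{L^2}\lesssim\ell L^{3/2}u^{3/2}.
$$
Thus the right side of (3.4) is
$$
\lesssim L^3\big(r+Nr+u+N^{-1/2}\big)\lesssim L^3T^{-1/30}.
$$

It remains to compute $\bar\Pi$. We have $\|\psi_{\beta,\ell/t}\|_{H^3}\lesssim r^{-9/2}$ and $|X(t)/t-v|\le r$. Hence (2.4) and (2.5) give
$$
\big|t^2(\psi_{\beta,\ell}*\mathbf F)(t,X(t))-\mathbf F_c^+(v)\big|\lesssim T^{-1/2}r^{-9/2}+r^{1/2}\Big(H_c(v)+r^{-3}\int_{|y-v|\le2r}H_c\,dy\Big).
$$
The integral of the right side over $\mathcal A$ is $\lesssim L^3T^{-1/20}$. The claim follows from $T\int_T^ts^{-2}ds=1-T/t$ and $3\delta-\frac1{30}<-\frac1{60}$. ∎

### 3.3. Characteristics with a bounded velocity distribution

**Proposition 3.3.** *Suppose that*
$$
|\{z\in\mathcal A:\ |V(T)-w|\le u\}|\le\Lambda u^3\qquad\text{for all }w\in\mathbb R^3.\tag{3.5}
$$
*Then*
$$
\int_{\mathcal A}\sup_{[T,t^*]}|\Pi|\,dz\lesssim1+LT^{-1/100}.
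$$

*Proof.* **Step 1: estimates at a fixed time.** Take $\ell=L$ and $N=\lceil T^{2/3}\rceil$. By covering, (3.5) gives $|\mathcal A|\lesssim1$, and it gives $|\{z\in\mathcal A:|tv-x|\le4L\}|\lesssim u^3$ for each $x$. Using (3.1) and Fubini's theorem, we find
$$
\int_{\mathcal A}\sup_{[T,t^*]}|\bar\Pi|\,dz\lesssim TL^{-3}u^3\int_T^{2T}\|\mathbf F(t)\|_{L^1(tU_{Q+2})}\,dt\lesssim1 .
$$

For $h\in2^{\mathbb Z}$ with $h\le2L$, let $I_h=h^{-2}\mathbf 1_{|x|\le h}*n$, so that $I\lesssim\sum_hI_h$. The integral of $n$ over any ball of radius $2L$ is $\lesssim u^3$. Together with (3.3), this gives
$$
\|I_h\|_{L^1}\lesssim h,\qquad \|I_h\|_{L^\infty}\lesssim u^3\min(h,h^{-2}).
$$
By interpolation,
$$
\|I_h\|_{L^2}\lesssim u^{3/2}\min(h,h^{-1/2}),\qquad\|I_h\|_{L^{5/2}}\lesssim u^{9/5}\min(h,h^{-4/5}).\tag{3.6}
$$
In particular, $\|I\|_{L^\infty}\lesssim u^3$ and $\|I\|_{L^2}\lesssim u^{3/2}$. The last two terms of (3.4) are therefore $\lesssim L^{3/2}T^{-1/3}\le LT^{-1/100}$.

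**Step 2: close encounters.** We claim that, for $1\le h\le L$,
$$
\frac1T\int_T^{2T}\!\!\iint_{|x-x'|\le2h}n(t,x)\,n(t,x')\,dx\,dx'\,dt\lesssim h^3u^3L^{-3/10}.\tag{3.7}
$$
Write the left side as an integral over pairs $z,z'\in\mathcal A$, and put $\theta=uL^{-1/10}$. By Liouville's theorem, the configurations with $|V(t)-V'(t)|\le\theta$ contribute $\lesssim h^3\theta^3$. This is the required size.

For the other configurations, let $\mathcal V(z)=\int_T^{t^*}|\dot V|\,dt$. By (2.2) and (3.3),
$$
\int_{\mathcal A}\mathcal V\,dz\lesssim T^{1/2}u^{3/2}=uL^{1/2}.
$$
Fix a pair $z,z'$. Divide the time interval before either one is stopped into at most $1+2(\mathcal V(z)+\mathcal V(z'))/\theta$ subintervals, on each of which $V-V'$ has variation at most $\theta/2$. Suppose that $|V-V'|>\theta$ at some time in a subinterval. Then the component of $X-X'$ in some fixed direction increases with speed at least $\theta/2$ throughout that subinterval. So the pair spends a time at most $8h/\theta$ within distance $2h$ during it.

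By (3.1), only pairs with $|v-v'|\le6u$ come within distance $2h$. For each $z$, the corresponding $z'$ have measure $\lesssim u^3$. The contribution of these configurations to (3.7) is thus
$$
\lesssim\frac{u^3h}{T\theta}\Big(1+\frac{uL^{1/2}}\theta\Big)\lesssim hu^3L^{-3/10},
$$
which proves the claim.

**Step 3: the Coulomb-type term.** Let $\|J\|_*=\big(T^{-1}\int_T^{2T}\|J(t)\|_{L^{5/2}}^{5/2}dt\big)^{2/5}$. We have
$$
\|I_h\|_{L^{5/2}}^{5/2}\le\|I_h\|_{L^\infty}^{1/2}\|I_h\|_{L^2}^2,\qquad \|I_h\|_{L^2}^2\lesssim h^{-1}\iint_{|x-x'|\le2h}n(x)\,n(x')\,dx\,dx'.
$$
Hence (3.7) gives
$$
\|I_h\|_*\lesssim u^{9/5}h^{2/5}L^{-3/25}\qquad(1\le h\le L).
$$
For $h\le1$ we have $I_h\le h^{-2}I_1$, so $\|I_h\|_*\lesssim u^{9/5}h^{-2}L^{-3/25}$. Use these bounds for $L^{-1/25}\le h\le L^{1/10}$, and use (3.6) for the other values of $h$. Summation gives
$$
\|I\|_*\lesssim u^{9/5}L^{-1/25}.
$$
By (2.3), with $Q+2$ in place of $Q$, the first term of (3.4) is therefore
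$$
\lesssim T^2\big(u^{9/5}L^{-1/25}T^{-3/5}+u^3T^{-1}\big)=L\big(L^{19/25}T^{-2/5}+u^2\big)\lesssim LT^{-1/100}.
$$
The last inequality uses $L\le T^{0.51}$. ∎

## 4. Wave operator formulation and scattering

### 4.1. Finite-time wave operator

Define the modified free flow and the finite-time wave operator by
$$
\Phi_c^{\rm mod}(t)(x,p)=\big(x+tv_c(p)-a_c(p)\log t,\ p\big),\qquad\mathcal W_c(t)=\Phi_c^{\rm mod}(t)^{-1}\circ\Phi_c(t).
$$
Both are measure-preserving bijections, and
$$
\mathcal W_c(t)=\big(Z_c(t)+a_c(P_c(t))\log t,\ P_c(t)\big),\qquad g_c(t)\circ\mathcal W_c(t)=f^0 .
$$
Put $\kappa=1/120$ and
$$
\begin{aligned}
\mathcal C_Q(t)&=\{z:\ |P(t)|\le Q,\ \ |K_c^+(V(t))|\le Q,\ \ |Z(t)|\le t^\delta\},\\
\mathcal B_Q(t)&=\{z:\ |P(t)|\le Q+2,\ \ |Z(t)|\le2t^\delta,\ \ H_c(V(t))>t^{1/4}\}.
\end{aligned}
$$
Liouville's theorem and Chebyshev's inequality give
$$
|\mathcal B_Q(t)|\lesssim t^{3\delta-1/4}\le t^{-\kappa}.\tag{4.1}
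$$

**Lemma 4.1.** *There is $s_0(Q)$, independent of $c$, with the following property. For $s\ge s_0(Q)$ there is a set $\mathcal G_Q(s)\subset\mathcal C_Q(s)\cap\mathcal S_c$, with $|\mathcal C_Q(s)\setminus\mathcal G_Q(s)|\lesssim s^{-\kappa}$, such that every $z\in\mathcal G_Q(s)$ satisfies*
$$
a^+=\lim_{n\to\infty}a_c(P(2^ns)),\qquad|\mathcal W_c^+(z)-\mathcal W_c(s)z|\lesssim s^{-\kappa}.
$$
*If in addition $t\ge s$ and $z\notin\mathcal B_Q(t)$, then $|\mathcal W_c(t)z-\mathcal W_c(s)z|\lesssim s^{-\kappa}$.*

*Proof.* Let $T_n=2^ns$. Apply Proposition 3.2 at time $T_n$ to the set $\{|P(T_n)|\le Q+1,\ |Z(T_n)|\le T_n^\delta\}$. The points at which the supremum in that proposition exceeds $T_n^{-\kappa}$ have measure $\lesssim T_n^{-\kappa}$. Remove from $\mathcal C_Q(s)$ these points and the sets $\mathcal B_Q(T_n)$, for all $n\ge0$. The remaining set is $\mathcal G_Q(s)$.

We show by induction that $z\in\mathcal G_Q(s)$ belongs to $\mathcal C_{Q+1}(T_n)$ for every $n$. Assume this up to $T=T_n$. Then $|\Pi|\le Q+2<T^\delta$ on $[T,t^*]$, so $t^*=2T$. Taylor's formula for $v_c$ gives, for $T\le t\le2T$,
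$$
V(t)=V(T)+\Big(\frac1T-\frac1t\Big)a_c(P(T))+O(T^{-1-\kappa}).
$$
By (3.2) it follows that
$$
P(t)=P(T)+O(T^{-1}),\qquad Z(t)=Z(T)-a_c(P(T))\log\frac tT+O(T^{-\kappa}).\tag{4.2}
$$
If $z\notin\mathcal B_Q(t)$, then (2.5) gives
$$
|K_c^+(V(t))-K_c^+(V(T))|+|a_c(P(t))-a_c(P(T))|\lesssim T^{-1/4},\tag{4.3}
$$
and hence
$$
|\mathcal W_c(t)z-\mathcal W_c(T)z|\lesssim T^{-\kappa}.\tag{4.4}
$$
In particular, this applies at $t=2T$.

The total increments of $P$ and $K_c^+(V)$ up to time $T_{n+1}$ are therefore $O(s^{-1/4})$. Also, $|Z(2T)|\le T^\delta+O(1)\le(2T)^\delta$. This closes the induction if $s_0$ is large.

By (4.3), $a_c(P(T_n))$ converges to some $a^+$, with error $O(T_n^{-1/4})$. By (4.4), $\mathcal W_c(T_n)z$ converges. Then (4.2) shows that $(Z(t)+a^+\log t,P(t))$ has the same limit as $t\to\infty$. Summing (4.4) gives the stated bounds. ∎

### 4.2. Limiting wave operator

For a function $\varphi$ on $\mathbb R^6$, define
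$$
\mathcal U_c(t)\varphi=\varphi\circ\mathcal W_c(t)\quad(t<\infty),\qquad\mathcal U_c(\infty)\varphi=\mathbf 1_{\mathcal S_c}\,\varphi\circ\mathcal W_c^+ .
$$

**Proposition 4.2.** *Up to a null set, $\mathcal S_c$ consists of the points $z$ for which there is $P^+\in\mathbb R^3$ with*
$$
|Z(2^n)|+2^n|P(2^n)-P^+|=o(2^{n\delta}).\tag{4.5}
$$
*Part 1 of Theorem 1.2 holds, so that $\mathcal U_c(\infty)$ is an isometry of $L^2(\mathbb R^6)$. For every $\varphi\in L^2(\mathbb R^6)$,*
$$
\lim_{s\to\infty}\ \sup_{1\le c\le\infty}\ \sup_{s\le t\le\infty}\|\mathcal U_c(t)\varphi-\mathcal U_c(s)\varphi\|_{L^2}=0.\tag{4.6}
$$

*Proof.* If $z$ scatters, then $Z=O(\log t)$. The identity $\frac d{dt}(X/t)=-Z/t^2$ then gives $V(t)-v_c(P^+)=O(t^{-1}\log t)$, and (4.5) follows.

Conversely, suppose that $z$ satisfies (4.5). By (4.1) and the Borel–Cantelli lemma, we may discard a null set and assume that
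$$
H_c(V(2^n))\le2^{n/4}\quad\text{for all large }n.\tag{4.7}
$$
Then (2.5) shows that $K_c^+(V(2^n))$ converges. So there is an integer $Q$ such that $z\in\mathcal C_Q(2^n)$ for all large $n$. After discarding another null set, again by Borel–Cantelli, we have $z\in\mathcal G_Q(2^n)$ for all large $n$. Hence $z$ scatters, and
$$
\mathcal W_c(2^n)z\to\mathcal W_c^+(z),\qquad a_c(P(2^n))\to a^+.
$$

Now let $\varphi\ge0$ be continuous and supported in $\{|x|,|p|\le R\}$. Fatou's lemma gives $\int\mathcal U_c(\infty)\varphi\le\int\varphi$. For $Q\ge R$, the part of $\{\mathcal U_c(s)\varphi>0\}$ on which $|K_c^+(V(s))|>Q$ has measure at most $C_R/Q$, by (2.5). On the remaining part, $|Z(s)|\le R+Q\log s$, so that part lies in $\mathcal C_Q(s)$ for large $s$. Apply Lemma 4.1 and (4.1), and let first $s\to\infty$ and then $Q\to\infty$. Since $\varphi$ is uniformly continuous, we obtain
$$
\lim_{s\to\infty}\ \sup_c\ \sup_{s\le t\le\infty}\int\big(\mathcal U_c(s)\varphi-\mathcal U_c(t)\varphi\big)_+\,dz=0.\tag{4.8}
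$$
Taking $t=\infty$ gives $\int\mathcal U_c(\infty)\varphi\ge\int\varphi$. Thus $\mathcal W_c^+$ preserves measure.

In particular, $H_c(v_c(P^+))<\infty$ almost everywhere on $\mathcal S_c$. Then (2.5), (4.5) and (4.7) give $a^+=a_c(P^+)$.

The two functions in (4.8) have the same integral, so their $L^1$ distance is twice the integral displayed there. They are also uniformly bounded. This proves (4.6) for our $\varphi$, and the general case follows by linearity and density. ∎

By definition of $f_c^+$, we now have
$$
g_c(t)=\mathcal U_c(t)^*f^0\qquad(t_0\le t\le\infty).\tag{4.9}
$$

**Lemma 4.3.** *The map $\mathcal W_\infty^+$ is injective outside a null set. Consequently, $f_\infty^+\circ\mathcal W_\infty^+=f^0$ almost everywhere on $\mathcal S_\infty$.*

*Proof.* We use a maximal function argument as in [9]. Let $\mathcal M(t,\cdot)$ be the Hardy–Littlewood maximal function of $|\nabla E_\infty(t)|$. Then
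$$
|E_\infty(t,x)-E_\infty(t,x')|\lesssim|x-x'|\big(\mathcal M(t,x)+\mathcal M(t,x')\big).
$$
By (2.3) and the Calderón–Zygmund inequality, $\|\mathcal M(t)\|_{L^{5/3}}\lesssim t^{-3/5}$.

The sets $\{z:|P(t)|\le Q,\ |Z(t)|\le Qt^\delta\text{ for all }t\ge t_0\}$, with $Q\in\mathbb N$, have finite measure and cover $\mathcal S_\infty$. At time $t$, the spatial density of such a set is $O(t^{-3(1-\delta)})$ in $L^\infty$, and hence $O(t^{-9(1-\delta)/5})$ in $L^{5/2}$. Since $1-\frac35-\frac95(1-\delta)<-1$, Hölder's inequality shows that
$$
\int_{t_0}^\infty t\,\mathcal M(t,X(t))\,dt<\infty\tag{4.10}
$$
for almost every $z\in\mathcal S_\infty$.

Suppose that $z,z'$ both satisfy (4.10) and $a^+=a_\infty(P^+)$, and that $\mathcal W_\infty^+(z)=\mathcal W_\infty^+(z')$. Then $Z-Z'\to0$. The difference $\xi=X-X'$ satisfies $\dot\xi\to0$ and
$$
\xi(t)=t\int_t^\infty s^{-2}\big(Z(s)-Z'(s)\big)ds\to0.
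$$
Integrating the equation for $\ddot\xi$ twice from infinity gives
$$
\sup_{s\ge t}|\xi(s)|\lesssim\sup_{s\ge t}|\xi(s)|\int_t^\infty s\big(\mathcal M(s,X(s))+\mathcal M(s,X'(s))\big)ds .
$$
Thus $\xi=0$ for large times, and so $z=z'$. An injective Borel map on a Borel set has a Borel inverse on its image, which gives the last assertion. ∎

**Lemma 4.4.** *Let $c_n\in[1,\infty]$ and $t_n,\bar t\in[t_0,\infty]$. If $\mathcal U_{c_n}(t_n)\to\mathcal U_\infty(\bar t)$ in the strong operator topology, then $g_{c_n}(t_n)\to g_\infty(\bar t)$ in $L^2_{\rm loc}(\mathbb R^6)$.*

*Proof.* Write $\mathcal U_n=\mathcal U_{c_n}(t_n)$. Fix a continuous, compactly supported $\varphi$, and put $h=\varphi\,g_\infty(\bar t)$. Since $\mathcal U_n$ preserves products, (4.9) gives $\varphi\,g_{c_n}(t_n)=\mathcal U_n^*(f^0\,\mathcal U_n\varphi)$. Since $\mathcal U_n$ is an isometry, $h=\mathcal U_n^*\mathcal U_nh$. Hence
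$$
\|\varphi\,g_{c_n}(t_n)-h\|_{L^2}\le\|f^0\,\mathcal U_n\varphi-\mathcal U_nh\|_{L^2}\longrightarrow\|f^0\,\mathcal U_\infty(\bar t)\varphi-\mathcal U_\infty(\bar t)h\|_{L^2}.
$$
The limit is zero. This is immediate if $\bar t<\infty$, and it follows from Lemma 4.3 if $\bar t=\infty$. ∎

### 4.3. Scattering

*Proof of Theorem 1.2.* Part 1 was proved in Proposition 4.2. Part 2 follows from (4.6), (4.9) and Lemma 4.4.

For part 3, note that $v_c(P^+)=V_c^+$ on $\mathcal S_c$, almost everywhere with respect to $f^0dz$. So the velocity distribution of $f_c^+$ is an absolutely continuous measure bounded above by $\mu_c$. Let $\Sigma$ be a Borel null set carrying the singular part of $\mu_c$. It remains to show that $f^0dz$-almost every $z$ with $V_c^+\notin\Sigma$ scatters.

It suffices to consider, for $k\in\mathbb N$, the sets
$$
\mathcal A^k=\Big\{z:\ f^0(z)\ge\frac1k,\quad V_c^+\in U_k\setminus\Sigma,\quad\frac{d\mu_c^{\rm ac}}{dy}(V_c^+)\le k\Big\}.
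$$
For every Borel set $O\subset\mathbb R^3$,
$$
|\{z\in\mathcal A^k:V_c^+\in O\}|\le k^2|O|.\tag{4.11}
$$
Call $b>0$ *admissible* if almost every $z\in\mathcal A^k$ satisfies
$$
|Z(T)|+T|V(T)-V_c^+|\le T^b\tag{4.12}
$$
for all sufficiently large $T\in2^{\mathbb N}$. By (1.3), Chebyshev's inequality and the Borel–Cantelli lemma, $b=0.51$ is admissible.

Suppose that $b\le0.51$ is admissible, and choose
$$
\max\big(b-\tfrac1{100},0\big)<b''<b'<b.
$$
For large dyadic $T$, let $L=T^b$, and let $\mathcal A$ be the subset of $\mathcal A^k$ on which (4.12) holds at time $T$. Then $|P(T)|\le k+1$ on $\mathcal A$, and (4.11) implies (3.5) with $\Lambda$ depending only on $k$. By Proposition 3.3, the measures of the sets
$$
\Big\{z\in\mathcal A:\ \sup_{[T,t^*]}|\Pi|>T^{b''}\Big\}
$$
are summable over dyadic $T$.

Thus, for almost every $z\in\mathcal A^k$ and all large dyadic $T$, we have $\sup_{[T,t^*]}|\Pi|\le T^{b''}<L$, and in particular $t^*=2T$. By (3.2),
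$$
|V(2T)-V(T)|\le T^{b''-1},\qquad|Z(2T)-Z(T)|\le3T^{b''}.
$$
Summing these inequalities shows that $b'$ is admissible.

After finitely many steps we reach an admissible exponent smaller than $\delta$. Then (4.5) holds almost everywhere on $\mathcal A^k$, and Proposition 4.2 completes the proof. ∎

## 5. Non-relativistic limit for the Vlasov–Maxwell system and scattering states

### 5.1. Non-relativistic limit on bounded time intervals

We need convergence on every bounded interval for the data (1.2), which may contain radiation. We include a short proof by a modulated energy argument (compare [6]).

**Proposition 5.1.** *For every $T<\infty$, the function $z\mapsto\sup_{t_0\le t\le T}|\Phi_c(t)z-\Phi_\infty(t)z|$ tends to zero locally in measure as $c\to\infty$.*

*Proof.* In this proof, constants may depend on $T$. Let $(E^{\rm fr},B^{\rm fr})$ solve the source-free Maxwell equations with data $(\tilde E,\tilde B)$ at time $t_0$. Kirchhoff's formula gives
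$$
\|E^{\rm fr}(t)\|_{L^\infty}\lesssim\varepsilon(t):=\big(1+c(t-t_0)\big)^{-1}.
$$
Let $B_1=\nabla\times(-\Delta)^{-1}j_\infty$. Then $\nabla\times B_1=j_\infty+\partial_tE_\infty$, and $B_1$ and $\partial_tB_1$ are bounded in $L^2$. The differences
$$
e=E_c-E_\infty-E^{\rm fr},\qquad b=B_c-c^{-1}B_1-B^{\rm fr},\qquad h=f_c-f_\infty
$$
satisfy
$$
\partial_te=c\nabla\times b-(j_c-j_\infty),\qquad \partial_tb=-c\nabla\times e-c^{-1}\partial_tB_1.
$$
Moreover, $h$ solves the transport equation in (1.1) with source
$$
-(v_c-p)\cdot\nabla_xf_\infty-\big(e+E^{\rm fr}+c^{-1}v_c\times B_c\big)\cdot\nabla_pf_\infty .
$$
Since $f_\infty$ is smooth and compactly supported, (2.1) gives
$$
\frac d{dt}\|h\|_{L^2}^2\lesssim\|h\|_{L^2}^2+\|e\|_{L^2}^2+\varepsilon^2+c^{-2}.\tag{5.1}
$$

To control large momenta, set $q(t)=q_0+q_1(t-t_0)$. Here $q_0\ge1$ bounds $|p|$ on the support of $f^0$, and the constant $q_1$ bounds $|E_\infty|+|E^{\rm fr}|$ uniformly in $c$. Then $f_\infty=0$ for $|p|>q(t)$. Splitting $j_c$ at $|p|=q$ gives
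$$
\frac12\frac d{dt}\big(\|e\|_{L^2}^2+\|b\|_{L^2}^2\big)\le-\iint_{|p|>q}v_c\cdot e\,f_c+C\big(\|h\|_{L^2}^2+\|e\|_{L^2}^2+\|b\|_{L^2}^2+c^{-2}\big).\tag{5.2}
$$
Let
$$
\omega(r)=c^2\Big(\sqrt{1+r^2/c^2}-1\Big),\qquad\mathcal T(t)=\iint\big(\omega(|p|)-\omega(q(t))\big)_+f_c\,dx\,dp.
$$
Since $\omega''\le1\le\sqrt2\,\omega'$ on $[1,\infty)$, we have
$$
\begin{aligned}
\mathcal T'&\le\iint_{|p|>q}\Big(v_c\cdot e+q_1\big(\omega'(|p|)-\omega'(q)\big)\Big)f_c\\
&\le\iint_{|p|>q}v_c\cdot e\,f_c+\sqrt2\,q_1\mathcal T.
\end{aligned}\tag{5.3}
$$
The integrals over $|p|>q$ cancel when (5.1)–(5.3) are added. At time $t_0$, the quantities $h$, $e$ and $\mathcal T$ vanish, and $\|b\|_{L^2}\lesssim c^{-1}$. Also, $\int_{t_0}^T\varepsilon^2dt\le c^{-1}$. Grönwall's inequality therefore gives $\|e\|_{L^2}^2\lesssim c^{-1}$ on $[t_0,T]$. It follows that
$$
\sigma_c:=|E_c-E_\infty|+c^{-1}|B_c|\longrightarrow0\quad\text{in }L^1_{\rm loc}([t_0,T]\times\mathbb R^3).
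$$

Now take $z$ in a bounded set. Stop its characteristic at the first time $\tau$ at which $|\Phi_c(t)z-\Phi_\infty(t)z|=1$, with $\tau=T$ if this does not happen. The stopped characteristics remain in a fixed bounded set. Since $E_\infty$ is Lipschitz,
$$
\sup_{t\le\tau}|\Phi_c(t)z-\Phi_\infty(t)z|\le C\Big(c^{-2}+\int_{t_0}^\tau\sigma_c(t,X_c(t))\,dt\Big).
$$
By Liouville's theorem, the right side tends to zero in $L^1(dz)$ on the bounded set. This proves the proposition. ∎

### 5.2. Non-relativistic limit for scattering states

*Proof of Theorem 1.3.* **Step 1: velocities.** The functions $V_c(t)$ are bounded in $L^2(f^0dz)$, uniformly in $c$ and $t$. So Proposition 5.1 gives, for every finite $T$,
$$
\sup_{t_0\le t\le T}\|V_c(t)-V_\infty(t)\|_{L^1(f^0dz)}\to0.
$$
For $T\le t\le\infty$, (1.3) gives
$$
\|V_c(t)-V_\infty(t)\|_{L^1(f^0dz)}\le\|V_c(T)-V_\infty(T)\|_{L^1(f^0dz)}+CT^{-1/2}.
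$$
Letting $c\to\infty$ and then $T\to\infty$ proves the statement about velocities in (1.5).

**Step 2: asymptotic forces.** For $|y|\le R\le c/2$, the integrand in (1.4) differs from $\mathcal E_\infty(y,w)$ by at most
$$
C\big(R/c+|w|^2/c^2\big)|y-w|^{-2}.
$$
The second moments of $\mu_c$ are uniformly bounded, so the contribution of this difference tends to zero in $L^1(\{|y|\le R\})$. The map $w\mapsto\mathcal E_\infty(\cdot,w)$ is bounded and uniformly continuous with values in that space. Since $V_c^+\to V_\infty^+$ in $L^1(f^0dz)$, we conclude that $K_c^+\to K_\infty^+$ in $L^1_{\rm loc}$. As $v_c$ tends to the identity in $C^1_{\rm loc}$, we also have $a_c\to a_\infty$ in $L^1_{\rm loc}$.

**Step 3: wave operators.** Let $c_n\to\infty$ and $t_n\to\bar t$ in $[t_0,\infty]$, where infinite values of $c_n$ and $t_n$ are allowed. We claim that
$$
\mathcal U_{c_n}(t_n)\to\mathcal U_\infty(\bar t)\quad\text{strongly on }L^2(\mathbb R^6).\tag{5.4}
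$$

Suppose first that $\bar t<\infty$. By Proposition 5.1 and Step 2, the maps $\Phi_{c_n}(t_n)$ and $\Phi_{c_n}^{\rm mod}(t_n)^{-1}$ converge locally in measure to $\Phi_\infty(\bar t)$ and $\Phi_\infty^{\rm mod}(\bar t)^{-1}$. All of these maps preserve measure. Hence the compositions of a continuous, compactly supported function with them converge locally in measure and have the same $L^2$ norm as their limit. They therefore converge in $L^2$. By density, both sequences of composition operators converge strongly, and so does their product.

Suppose next that $\bar t=\infty$. For fixed finite $s$, we have $\mathcal U_{c_n}(s)\varphi\to\mathcal U_\infty(s)\varphi$ by the previous case. By (4.6), both
$$
\limsup_{n\to\infty}\|\mathcal U_{c_n}(t_n)\varphi-\mathcal U_{c_n}(s)\varphi\|_{L^2}\qquad\text{and}\qquad\|\mathcal U_\infty(\infty)\varphi-\mathcal U_\infty(s)\varphi\|_{L^2}
$$
tend to zero as $s\to\infty$. This proves (5.4).

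**Step 4: profiles.** By (5.4) and Lemma 4.4, both $g_{c_n}(t_n)$ and $g_\infty(t_n)$ converge to $g_\infty(\bar t)$ in $L^1_{\rm loc}$. Every sequence in $[t_0,\infty]$ has a convergent subsequence, so (1.5) follows.

All these profiles are nonnegative and have mass at most $M$. By Theorem 1.2, $g_\infty(\bar t)$ has mass at least $M-m_\infty$. Convergence on large compact sets therefore implies
$$
\limsup_{n\to\infty}\|g_{c_n}(t_n)-g_\infty(\bar t)\|_{L^1(\mathbb R^6)}\le M-\|g_\infty(\bar t)\|_{L^1}\le m_\infty ,\tag{5.5}
$$
and the same bound holds for $g_\infty(t_n)$. Taking $t_n=\infty$ gives the first inequality in (1.6). The second follows from Fatou's lemma and $\|f_c^+\|_{L^1}=M-m_c$. Finally, if $m_\infty=0$, then (5.5) and the same subsequence argument give (1.5) with $\Omega=\mathbb R^6$. ∎
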